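\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\dfb}{\mathrel{\bullet\!\!-}}
\newcommand{\ada}{\mbox{\large $\sqcap$}}
\newcommand{\nil}{\mathsf{nil}}
\newcommand{\St}{{\cal S}}
\newcommand{\seq}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definitionn}[theorem]{Definition}
\newtheorem{examplee}[theorem]{Example}
\newenvironment{definition}{\begin{definitionn}\em}{\end{definitionn}}
\newenvironment{example}{\begin{examplee}\em}{\end{examplee}}
\newenvironment{proof}{{\bf Proof.} }{\ $\Box$\vspace{.1in}}

\begin{document}

\title{Post's theorem in an infinite polynomial hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\em Post's theorem} identifies the sets that are both $\Sigma_k$ and $\Pi_k$ with those decidable from a $\Sigma_{k-1}$ oracle. It has been an open problem whether, relative to some oracle, its polynomial-time analogue can hold at every level of an infinite polynomial hierarchy. Generic oracles can provide it at the first level, and are known to violate it at all other levels. This paper constructs a decidable oracle relative to which the polynomial hierarchy is infinite and, for every $k\geq 1$, any two disjoint $\Sigma^p_k$ sets are separated by a $\Delta^p_k$ set. In particular, $\Delta^p_k=\Sigma^p_k\cap\Pi^p_k$ for all $k$. Separation is treated as a game in which a resource may be replicated a limited number of times, a game that resembles Japaridze's dfb-reduction. Each such game is either refuted by a choice of the oracle or won by one strategy under all choices that remain.
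\end{abstract}

\section{Introduction}\label{intro}

{\em Post's theorem} says that a set belongs to both $\Sigma_k$ and $\Pi_k$ iff it can be decided with an oracle for $\Sigma_{k-1}$. Together with the fact that no two levels coincide, it gives the arithmetical hierarchy its familiar shape. The polynomial hierarchy \cite{Sto76} is built by the same recipe, with $\Delta^p_k={\rm P}^{\Sigma^p_{k-1}}$, and one may ask whether it can have the same shape:
\begin{equation}\label{shape}
\Sigma^p_k\neq\Sigma^p_{k+1}\quad\mbox{and}\quad \Delta^p_k=\Sigma^p_k\cap\Pi^p_k\quad\mbox{for every }k\geq 1.
\end{equation}
This is not expected to be true, as the case $k=1$ would put factoring in P. But it has not been refuted, and it has not been known whether (\ref{shape}) holds relative to some oracle. Fortnow \cite{For16} puts the question first on a list of his favorite open problems. We assume that the reader knows the basic facts about the polynomial hierarchy and relativization.

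So far only the first level has yielded. Baker, Gill and Solovay \cite{BGS75} gave an oracle with ${\rm P}={\rm NP}\cap{\rm coNP}\neq{\rm NP}$. Yao \cite{Yao85} and H{\aa}stad \cite{Has86} made the hierarchy infinite, and it is now known to be infinite relative to a random oracle \cite{RST15}. The two features can be combined by adding a generic oracle to a PSPACE-complete one, by the method of Blum and Impagliazzo \cite{BI87}. Buhrman et al.\ \cite{BFKRV} even made all total NP search problems easy while keeping the hierarchy infinite. Blum and Impagliazzo asked whether generic oracles also give $\Delta^p_k=\Sigma^p_k\cap\Pi^p_k$ for $k\geq 2$. Fortnow and Yamakami \cite{FY96} showed that they violate this equation for every such $k$. We know of no earlier oracle that combines an infinite hierarchy with the equation even for the single value $k=2$.

The present paper solves the oracle problem for all levels at once. Theorem \ref{main} gives a decidable oracle relative to which (\ref{shape}) holds and, more strongly, any two disjoint $\Sigma^p_k$ sets are separated by a $\Delta^p_k$ set. Hence no relativizing argument can refute (\ref{shape}). Nothing is claimed about the unrelativized hierarchy.

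The construction has a parallel in Japaridze's paper \cite{Jap10}. There a reduction is a game in which the machine may replicate a resource finitely many times, and completeness is proved through a dichotomy: either one strategy wins under all interpretations, or a counterstrategy finds an interpretation that defeats the machine. Here the oracle corresponds to the interpretation, and we count the replications. No theorem of \cite{Jap10} is needed in the proofs, and dichotomies of this kind have their own history in oracle constructions.

Several tools are borrowed. The strategy of Section \ref{replic} is the one found in \cite{BI87,HH90,Tar89}. Our trees are versions of Sipser's formulas \cite{Sip83}. Coding answers into what a random restriction leaves undetermined goes back to Ko \cite{Ko89}. Revealing successive restrictions at successive lengths is an idea of Impagliazzo \cite{Imp11}, developed by Hirahara and Nanashima \cite{HN21}, who also use switching over non-Boolean alphabets. Our switching lemma is proved by Razborov's method \cite{Raz95}. The contribution is a family of oracles on which the dichotomy holds at every level, together with a way of acting at one level without harming the others.

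\section{The construction, informally}\label{informal}

In the notation of \cite{Jap10}, $\ada$ is a choice made by the environment and $\sqcup$ is a choice made by the machine. In the {\bf dfb-reduction} $A\dfb B$, the machine has to solve $B$, using $A$ as a resource of which it may make finitely many copies. Consider
\begin{equation}\label{game}
\ada z\bigl(Q(z)\sqcup\neg Q(z)\bigr)\ \dfb\ \ada x\bigl(\neg A_0(x)\sqcup\neg A_1(x)\bigr).
\end{equation}
Given $x$, the machine must name one of $A_0,A_1$ that does not contain $x$, and each copy of the resource answers one question about $Q$. A solution separates $A_0$ from $A_1$. When the two sets are complementary, it decides them. We want (\ref{game}) to be solvable in polynomial time whenever $A_0,A_1$ are disjoint $\Sigma^p_k$ sets and $Q$ is $\Sigma^p_{k-1}$-complete.

Let us try the dichotomy. If some oracle puts some $x$ into both sets, we choose that oracle and are rid of the pair. Otherwise we look for a strategy that works under every oracle. For $k=1$ there is one, because membership in either set is certified by a few oracle bits. For $k=2$ there need not be. Let the oracle send $N-1$ pigeons to $N$ holes, and let $A_b$ say that no hole is shared and some hole of parity $b$ is empty. These two statements are never both true, yet NP questions give little help in finding the empty hole.

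We therefore work with a narrower family of oracles. The undetermined bits are leaves of trees, and a node is true when none of its children is. At the low levels each node has at most one true child, which can be found by binary search. A random restriction fixes most nodes, but leaves every root undetermined. After it, the truth of a $\Sigma_k$ statement is certified by the behavior of a few nodes of level below $k$. So the strategy for $k=1$ applies again, with nodes in place of bits.

Two difficulties remain. First, the strategy depends on the restriction and has to be written into the oracle, where slower machines can read it. We handle this by restricting again each time the running time is squared. Second, getting rid of a pair of level $k$ may give a node of level $k$ many true children, which ruins the strategies for higher levels. We handle this by writing down the answers that those levels need. Each answer is recorded by whether a certain root of level $k$ has a true child. A $\Delta^p_{k+1}$ machine can read such a record, and we can write it using a child that the certificates of the discarded pair do not mention.

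\section{Tests, forests and conditions defined formally}\label{formal}

A {\bf test} of {\bf level} $j\geq 0$ is an expression
\[{\sf Q}_1y_1\ldots{\sf Q}_jy_j\ C(y_1,\ldots,y_j),\]
where the quantifiers alternate, the $y_i$ are possibly empty blocks of Boolean variables, and $C$ is a Boolean circuit with oracle gates. It is a {\bf $\Sigma_j$ test} if $j=0$ or ${\sf Q}_1=\exists$. Its {\bf size} is $j$ plus the number of gates and wires of $C$. We use the following standard facts.
\begin{description}
\item[(T1)] A test of size $\leq S$ depends only on oracle strings of length $\leq S$. If its level is $0$, it can be evaluated with at most $S$ queries. Substituting constants for $y_1$ lowers the level and does not increase the size.
\item[(T2)] For all large $S$, tests of size $\leq S$ have codes shorter than $S^2$ bits. So there are fewer than $2^{S^2}$ of them.
\item[(T3)] Relative to an oracle $O$, a set is in $\Sigma^p_k$ iff it has the form $\{x\mid f(x)\mbox{ is true under }O\}$, where $f$ is an unrelativized polynomial-time function whose values are $\Sigma_k$ tests. A set is in $\Delta^p_k$ iff it is decidable in polynomial time by asking for the truth values of $\Sigma_{k-1}$ tests.
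\end{description}

Given numbers $M_1,\ldots,M_d$, a {\bf forest} is a finite collection of trees of heights between $1$ and $d$. Leaves have {\bf level} $0$, and a node of level $h\geq 1$ has $M_h$ children, all of level $h-1$. A node that is not a leaf is {\bf inner}.

\begin{definition}\label{state}
A {\bf state} assigns truth values to the leaves. It is extended upwards by declaring an inner node true iff none of its children is true. A root is {\bf marked} if it has a true child, and {\bf clear} otherwise. A state is {\bf $j$-regular} if every inner node of level $\leq j$ has at most one true child, and every root of level $\leq j$ is clear.

In a $j$-regular state, a {\bf probe} at a node $v$ of level $\leq j$ returns the truth value of $v$ and, if $v$ has a true child, that child. A {\bf $j$-strategy} is an adaptive procedure that makes such probes and outputs a bit. Its {\bf cost} is the largest number of probes it makes.
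\end{definition}

Thus the cost is the number of copies of the probing resource that the strategy needs.

\begin{definition}\label{cond}
A {\bf condition} is a partial function $\rho$ that sends some inner non-root nodes $v$ to a child $\rho(v)$ of $v$. The nodes in its domain and their descendants are {\bf dead}, and all other nodes are {\bf alive}. We require that every dead inner node is in the domain, and that every alive inner node has an alive child.

A state {\bf obeys} $\rho$ if every dead child of an alive node is false, and no dead inner node $v$ has a true child other than $\rho(v)$. We write $\St_j(\rho)$ for the set of $j$-regular states obeying $\rho$.
\end{definition}

Working downwards from the maximal dead nodes, which are false, we see that $\rho$ determines the truth value of every dead node. Clearly $\St_{j+1}(\rho)\subseteq\St_j(\rho)$.

A condition $\rho'$ {\bf refines} $\rho$ if it extends $\rho$ and each of its new values is a $\rho$-alive node. In that case every state obeying $\rho'$ obeys $\rho$. Indeed, let $c$ be a $\rho$-dead child of a $\rho$-alive node $v$. Either $v$ is $\rho'$-alive, or $\rho'(v)\neq c$. In both cases $c$ is false in any state obeying $\rho'$.

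Next we describe $\St_j(\rho)$ by independent coordinates.

\begin{definition}\label{val}
The {\bf $0$-variables} of $\rho$ are its alive leaves. For $j\geq 1$, the {\bf $j$-variables} are the alive inner non-root nodes of level $\leq j$. The {\bf ordinary values} of an inner node are its alive children, and a leaf has the single ordinary value $0$. A {\bf $j$-valuation} $\omega$ gives each $j$-variable an ordinary value, except that variables of level exactly $j$ may instead get the value $\nil$.

The state $[\omega]$ is defined from the top down. Dead nodes have the truth values determined by $\rho$. Roots of level $\leq j$ are true. An alive non-root node $v$ of level $j$ is true iff $\omega(v)=\nil$. An alive node $c$ of level $<j$ with parent $v$ is true iff $v$ is false and $\omega(v)=c$.

An {\bf ordinary literal} is a statement $\omega(v)=c$ or $\omega(v)\neq c$, where $c$ is an ordinary value of $v$.
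\end{definition}

Under these rules an alive inner node of level $\leq j$ has no true child when it is true, and exactly one when it is false. So the rules agree with Definition \ref{state}, and $[\omega]\in\St_j(\rho)$.

\begin{example}
Take one tree of height $2$ with $M_1=M_2=2$, and the empty condition. Let $u,v$ be the children of the root. Consider the $1$-valuation that sends $u$ to its second child and $v$ to $\nil$. Its only true leaf is the second child of $u$. So $u$ is false, $v$ is true, and the root is marked. This state is $1$-regular but not $2$-regular.
\end{example}

\begin{lemma}\label{coord}
Let $\rho$ be a condition and $j\geq 0$.
\begin{enumerate}
\item Every $s\in\St_j(\rho)$ equals $[\omega_s]$ for a $j$-valuation $\omega_s$ whose value at any variable $v$ is determined by a probe at $v$.
\item In $[\omega]$, the answer to a probe at a node of level $\leq j$ depends on at most $j+1$ variables, all in the tree of that node.
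\item If the level of that node is below $j$, then each possible answer is expressed by a disjunction of conjunctions of at most $j+1$ ordinary literals.
\end{enumerate}
\end{lemma}

\begin{proof}
{\em Clause 1}: If $v$ is a false inner node, let $\omega_s(v)$ be its true child, which is alive because $s$ obeys $\rho$. If $v$ is a false leaf, let $\omega_s(v)=0$. If $v$ is true, let $\omega_s(v)$ be $\nil$ when $v$ has level $j$, and the leftmost alive child of $v$ otherwise. Downward induction gives $[\omega_s]=s$.

{\em Clause 2}: Probes at dead nodes and roots have fixed answers. For any other node $v$, only $v$ and its ancestors of level $\leq j$ matter.

{\em Clause 3}: An alive child $c$ of a variable $u$ of level $j$ is true iff $\omega(u)=c$. A child of a root of level $\leq j$ is false. Going down from there, the truth value of $v$ is determined by the truth values of the at most $j$ literals $\omega(u)=c$ in which $u$ is a variable above $v$ and $c$ is the child of $u$ on the way to $v$. If $v$ is inner and false, one more literal identifies its true child.
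\end{proof}

\section{A strategy with few replications}\label{replic}

Let $\Omega$ be a finite product of finite nonempty sets, and let $F$ be a predicate on $\Omega$. A {\bf certificate} for $F$ is an assignment to some of the coordinates such that $F$ holds at every point extending it. We say that $F$ has {\bf width} $\leq w$ if every point satisfying $F$ extends a certificate on at most $w$ coordinates.

\begin{lemma}[\cite{BI87,HH90,Tar89}]\label{sep}
Let $F_0,F_1$ be predicates of width $\leq w$ on $\Omega$. Either some point satisfies both, or there is a procedure that reads at most $w^2$ coordinates of any $\omega\in\Omega$ and outputs a $b$ with $F_b(\omega)$ false.
\end{lemma}

\begin{proof}
Assume no point satisfies both. Call a certificate for $F_0$ on at most $w$ coordinates {\em open} if it agrees with all values read so far. Repeat the following $w$ times: if there is an open certificate, choose one and read its coordinates. At the end, output $1$ if some certificate is still open, and $0$ otherwise.

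If $F_0(\omega)$ holds, one of its certificates stays open, and the output is $1$. Suppose $F_1(\omega)$ holds, with a certificate $c$ on at most $w$ coordinates. Any open certificate contradicts $c$ at some coordinate, for otherwise a common extension would satisfy both predicates. That coordinate has not yet been read, since both certificates agree with the values read. So each round that finds an open certificate reads a new coordinate of $c$. Hence no certificate is open at the end, and the output is $0$.
\end{proof}

\section{Thinning a forest}\label{thin}

We need the following switching lemma. Its proof is in Section \ref{appendix}.

\begin{lemma}\label{switch}
Consider finitely many variables $v$, each ranging over a finite set $A_v$ of ordinary values and possibly also over $\nil$. Let $F$ be a disjunction of conjunctions of at most $w$ ordinary literals, where $1\leq w<|A_v|$ for all $v$. Choose a partial assignment $\sigma$ as follows. Independently, each $v$ is left unassigned with probability $p_v$, where $0<p_v\leq 1/(32w|A_v|^2)$, and otherwise gets a uniformly random element of $A_v$.

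Then, for any $r\geq 1$, except with probability at most $2^{-r}$, the value of $F$ on the total assignments extending $\sigma$ can be computed by adaptively reading at most $r$ variables, all occurring in $F$.
\end{lemma}

Given positive integers $W$ and $R$, from now on the numbers of children are
\begin{equation}\label{fanin}
M_1=W,\qquad M_{h+1}=W(2/p_h)^R,\qquad\mbox{where}\quad p_h=\frac{1}{32WM_h^2}.
\end{equation}
A condition is {\bf $\ell$-wide} if, for each $h\geq 1$, every alive node of level $h+1$ has at least $M_{h+1}(p_h/2)^\ell$ alive children. The empty condition is $0$-wide. In an $\ell$-wide condition with $\ell\leq R$, every alive inner node has at least $W$ alive children.

For the rest of this section, the leaves of the forest are distinct strings, and leaves of the same tree have the same length. We fix $S$, and fix the oracle on all strings of length $\leq S$ that are not leaves. A state puts its true leaves into the oracle, and so gives a truth value to every test of size $\leq S$. A tree is {\bf visible} if its leaves have length $\leq S$. We assume that (T2) holds for $S$, that
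\begin{equation}\label{small}
2w<W,\quad\mbox{where}\quad w=2(d+1)S^2,
\end{equation}
and that the forest has at most $\frac12e^{W/4}$ nodes.

\begin{lemma}\label{thinning}
Let $\rho$ be an $\ell$-wide condition with $\ell+d\leq R$. There is an $(\ell+d)$-wide condition $\rho^*$, obtained from $\rho$ by successive refinements, with the following property. For every $j\leq d$, every test of level $j$ and size $\leq S$ is computed on $\St_j(\rho^*)$ by a $j$-strategy of cost $\leq 2S^2$ that probes only visible trees.
\end{lemma}

\begin{proof}
We construct conditions $\rho^0,\ldots,\rho^d$, each refining the previous one, such that $\rho^j$ is $(\ell+j)$-wide and the tests of level $j$ have the required strategies on $\St_j(\rho^j)$. Since $\St_j(\rho^d)\subseteq\St_j(\rho^j)$, we can then take $\rho^*=\rho^d$. By (T1), $\rho^0=\rho$ will do. Suppose $\rho^{j-1}$ has been constructed.

{\em Writing the tests as disjunctions.} Let $\tau$ be a test of level $j$ and size $\leq S$. Either $\tau$ or its negation is a disjunction of possibly negated tests of level $j-1$ and size $\leq S$. On $\St_j(\rho^{j-1})\subseteq\St_{j-1}(\rho^{j-1})$, each of these is a disjunction of conjunctions of at most $2S^2$ answers to probes at levels below $j$. By clause 3 of Lemma \ref{coord}, $\tau$ or its negation is therefore expressed, on the $j$-valuations of $\rho^{j-1}$, by a disjunction $F_\tau$ of conjunctions of at most $w$ ordinary literals. All variables of $F_\tau$ lie in visible trees.

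{\em Choosing the restriction.} Choose $\sigma$ as in Lemma \ref{switch}, leaving each $j$-variable of level $h$ unassigned with probability $p_h$. The lemma applies because such a variable has between $W$ and $M_h$ ordinary values, and $w<W$. Take $r=2S^2$. By (T2), the probability that the conclusion of the lemma fails for some $F_\tau$ is below $1/2$.

Now consider an alive node of level $h+1$, where $1\leq h\leq j$. The expected number $\mu$ of its alive children left unassigned satisfies
\[\mu\ \geq\ 2M_{h+1}(p_h/2)^{\ell+j}\ \geq\ 2W.\]
By the Chernoff bound, fewer than $\mu/2$ are left with probability at most $e^{-\mu/8}\leq e^{-W/4}$. The probability that this happens at some node is at most $1/2$. Fix a $\sigma$ for which neither kind of failure occurs.

{\em Defining $\rho^j$.} Kill every $j$-variable $v$ such that $\sigma$ assigns a value to $v$ or to an ancestor of $v$. Put $\rho^j(v)=\sigma(v)$ if the latter is defined. Otherwise let $\rho^j(v)$ be any $\rho^{j-1}$-alive child of $v$. The result refines $\rho^{j-1}$. A surviving node keeps all its alive children that $\sigma$ left unassigned, so $\rho^j$ is $(\ell+j)$-wide.

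{\em Obtaining the strategies.} Let $s\in\St_j(\rho^j)$. Define a $j$-valuation $\omega$ of $\rho^{j-1}$ as follows. On the surviving variables it is the valuation $\omega_s$ given by Lemma \ref{coord} for $\rho^j$. On each newly killed variable $v$ it is $\rho^j(v)$. Then $\omega$ extends $\sigma$.

We also have $[\omega]=s$. Indeed, a newly killed node of level $j$ has a surviving parent, so it is false in $s$, as it is in $[\omega]$. The other alive nodes of level $j$ and the roots of lower level also have the same truth values in both states. Further, whenever a variable $v$ is false in $s$, its true child in $s$ is $\omega(v)$. So the two states agree by downward induction.

Each value of $\omega$ is either fixed in advance or determined by one probe. Hence the procedure that computes $F_\tau$ on the extensions of $\sigma$ gives the required strategy for $\tau$.
\end{proof}

\begin{lemma}\label{cert}
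Let $\rho^*$ be as above, and $1\leq k\leq d$. On the $(k-1)$-valuations of $\rho^*$, the following predicates have width $\leq w$, with certificates that lie in visible trees:
\begin{enumerate}
\item every test of level $k-1$ and size $\leq S$, and its negation;
\item every $\Sigma_k$ test of size $\leq S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The value of a test of level $k-1$ at $[\omega]$ is fixed by the answers to at most $2S^2$ probes. By clause 2 of Lemma \ref{coord}, these are fixed by the values of at most $2kS^2\leq w$ variables. A $\Sigma_k$ test is a disjunction of tests of level $k-1$, and a certificate for a disjunct is a certificate for the whole.
\end{proof}

\section{The oracle $O$}\label{oracle}

\subsection{Names}

The oracle will contain only {\bf leaf strings} and {\bf plan strings}. We use a polynomial-time tuple coding in which the length of a tuple is determined by the lengths of its components, exceeds each of them, and is linear in their sum.

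The {\bf name} of a tree of height $k$ is a tuple $z=\seq{1^n,M_1,\ldots,M_k,i,a}$, where all $M_h\leq 2^n$, and $i,a$ serve to tell trees apart. Its leaves are the strings $\seq{0,z,u_k,\ldots,u_1}$, with each $u_h<M_h$ written in $n$ bits. A leaf is true iff it is in the oracle.

For a node $v$ of level $h\geq 1$, the statement ``one of the first $m$ children of $v$ is true'' is a $\Sigma_h$ test of size polynomial in $|z|$. It has $h$ alternating quantifiers, and it asserts the membership of the leaf if $h$ is odd and denies it if $h$ is even. This has two consequences. First, a probe at a node of level $h$ can be carried out, by binary search, with at most $n+1$ tests of the form $\Sigma_h$. Second, relative to any oracle,
\[L_k=\{z\mid z\mbox{ names a tree of height $k$ whose root is marked}\}\ \in\ \Sigma^p_k.\]

\subsection{Requirements, steps and plans}

Fix an effective list $Q_1,Q_2,\ldots$ of all requirements of the following two kinds. The number $k$ is the {\bf level} of the requirement. The functions are given by clocked polynomial-time machines, with ill-formed outputs read as a fixed false test.
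\begin{itemize}
\item A {\bf separation requirement} is a triple $(k,f_0,f_1)$, where $k\geq 1$ and the values of $f_0,f_1$ are $\Sigma_k$ tests.
\item A {\bf hardness requirement} is a pair $(k,f)$, where $k\geq 2$ and the values of $f$ are $\Sigma_{k-1}$ tests.
\end{itemize}
Each requirement will {\bf act} at most once. Until it does, it is {\bf pending}.

The construction proceeds in {\bf steps} $t=0,1,2,\ldots$. Put $S_t=2^{2^t}$. For a separation requirement $Q_i=(k,f_0,f_1)$, an input $x$ {\bf belongs to} step $t$ if $t$ is least such that $|x|$ and the sizes of $f_0(x),f_1(x)$ are all $\leq S_t$. Only finitely many inputs belong to each step, and $S_t$ is bounded by a polynomial in $|x|$.

A {\bf plan} for $(i,x)$ is a finite binary decision tree. Its inner vertices are labeled with $\Sigma_{k-1}$ tests, and its terminal vertices with bits. It is {\bf correct} if following it under $O$ leads to a bit $b$ such that $f_b(x)$ is false under $O$. To {\bf write} the plan at step $t$ is to put into $O$ those strings $\seq{1,1^{S_t},i,x,\pi,m}$ for which the $m$th bit of a self-delimiting code of the label at vertex $\pi$ is $1$. When step $t$ ends, all other plan strings containing $1^{S_t}$ in that position are excluded from $O$. Plan strings of step $t$ are longer than $S_t$, so tests of size $\leq S_t$ do not depend on them.

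\subsection{Stages}

The steps are grouped into consecutive {\bf stages}. At the start of a stage, let $Q_g=(k,f)$ be the first pending hardness requirement, and let $d$ be the largest level among $Q_1,\ldots,Q_g$. Choose $T\geq 1$ so that, for all large $n$, the values of $f$ on inputs of length $\leq n^2$ have size $\leq n^{2^T}$. Then choose a large step number $t_0$, not yet reached, and put
\[n=S_{t_0},\qquad S_*=S_{t_0+T}=n^{2^T},\qquad W=S_*^3,\qquad R=dT.\]
Define $M_1,\ldots,M_d$ by (\ref{fanin}).

The forest of the stage consists of one {\bf bundle} for each $i\leq g$. The {\bf index} of this bundle is $i$, and its {\bf level} is that of $Q_i$. All its trees have that height, and their names contain $1^n$ and $i$. They are:
\begin{itemize}
\item a {\bf flag} and a {\bf target}, with $a=0$ and $a=1$ respectively;
\item a {\bf note} for each pair $(t,\tau)$, where $t_0<t\leq t_0+T$ and $\tau$ is a test of size $\leq S_t$, with $a=\seq{1^{S_t},\tau}$.
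\end{itemize}
All leaves of the forest are longer than $n$, and the leaves of a note for $(t,\tau)$ are longer than $S_t$. Strings that are not leaves of the forest of any stage, and are not plan strings, stay outside $O$.

For fixed $g,d,T$, the numbers $W$ and $M_h$ are polynomial in $n$, and there are at most $g(2+T2^{S_*^2})$ trees. So we can take $t_0$ so large that all of the following hold:
\begin{itemize}
\item $n\geq g$, $n>4(d+1)$, all $M_h\leq 2^n$, and (T2) holds for all $S\geq n$;
\item the forest has at most $\frac12e^{W/4}$ nodes;
\item the names of flags and targets have length $\leq n^2$, and $f$ sends the name of the target of bundle $g$ to a test of size $\leq S_*$.
\end{itemize}
The numerical assumptions of Section \ref{thin} then hold for every $S=S_t$ with $t_0<t\leq t_0+T$.

The steps $t\leq t_0$ of the stage are {\bf idle}. At an idle step the oracle is already fixed on all strings of length $\leq S_t$. For each separation requirement $Q_i$ with $i\leq t$ and each $x$ belonging to step $t$, we write the one-vertex plan that answers $0$ if $f_0(x)$ is false, and $1$ otherwise.

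The later steps of the stage are {\bf active}. At an active step $t$, the oracle is fixed on all strings of length $\leq S_t$ other than the leaves of the present forest. Let $\rho_{t_0}$ be the empty condition. An active step has three parts.

\paragraph{Part 1: thinning.} Apply Lemma \ref{thinning} to $\rho_{t-1}$ with $S=S_t$, and call the result $\rho_t$. It is $d(t-t_0)$-wide. Let $w=2(d+1)S_t^2$.

For $i\leq g$, with $Q_i$ of level $k$, let $\Omega_i^t$ be the set of those $(k-1)$-valuations of $\rho_t$ that give $\nil$ to no child of a root in a bundle of level $k$ and index $\leq i$. This is a product set. Call a separation requirement $Q_i$ {\bf refutable} at step $t$ if, for some $x$ belonging to step $t$ and some $\omega\in\Omega_i^t$, both $f_0(x)$ and $f_1(x)$ are true in $[\omega]$.

\paragraph{Part 2: planning.} For each pending separation requirement $Q_i=(k,f_0,f_1)$ with $i<g$ that is not refutable at step $t$, and each $x$ belonging to step $t$, write the following plan.
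\begin{description}
\item[(P1)] Go through the bundles of level $<k$, in order of increasing level and, within a level, of increasing index. For each, ask whether the root of its flag is marked. At the first positive answer, ask whether the root of the note for $(t,f_0(x))$ in that bundle is marked. Output $1$ if it is, and $0$ otherwise.
\item[(P2)] If none of those flags is marked, run the procedure of Lemma \ref{sep} for $f_0(x)$ and $f_1(x)$ on $\Omega_i^t$. Obtain each coordinate by a probe, as in clause 1 of Lemma \ref{coord}. If a probe gives an answer that is impossible in $\Omega_i^t$, output $0$.
\end{description}
The procedure in (P2) exists by Lemma \ref{cert} and non-refutability. It reads at most $w^2$ variables, which can be taken to lie in visible trees. All questions in (P1) and (P2) concern nodes of level $\leq k-1$, so they are $\Sigma_{k-1}$ tests. The trees involved have names of length $O(S_t^2)$, and $d,g\leq n\leq S_t$. Hence there is an absolute constant $c$ such that every plan of step $t$ has depth and label lengths at most $S_t^c$.

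\paragraph{Part 3: acting.} There are three cases.

{\em Case 1:} Some pending separation requirement $Q_i$ with $i<g$ is refutable at step $t$. The one with least index acts. Take $x$ and $\omega\in\Omega_i^t$ witnessing refutability. By Lemma \ref{cert}, there is a set $N$ of at most $2w$ variables whose values under $\omega$ certify both $f_0(x)$ and $f_1(x)$.

{\em Case 2:} Case 1 does not apply, and $t=t_0+T$. Then $Q_g=(k,f)$ acts, and we put $i=g$. Let $z$ be the name of the target of bundle $g$. Take any $(k-1)$-valuation $\omega$ of $\rho_t$ that does not use $\nil$. By Lemma \ref{cert}, there is a set $N$ of at most $w$ variables whose values under $\omega$ fix the truth value of $f(z)$.

{\em Case 3:} Neither of the above applies. We pass to the next active step.\medskip

In Cases 1 and 2, all roots of bundle $i$ are clear in $[\omega]$. To {\bf mark} a tree of this bundle is to change $\omega$ to $\nil$ at an alive child of its root that is not in $N$. Such a child exists, because the root has at least $W>2w$ alive children. Marking changes no leaves outside that tree. We do the following, in order.
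\begin{enumerate}
\item Mark the flag of bundle $i$.
\item In Case 2, mark the target of bundle $i$ iff $f(z)$ is false.
\item For $t'=t_0+1,\ldots,t$ in turn, and each test $\tau$ of size $\leq S_{t'}$, mark the note of bundle $i$ for $(t',\tau)$ iff $\tau$ is true in the current state.
\end{enumerate}
Finally, put the true leaves of the resulting state $s$ into $O$, exclude the other leaves of the forest, and end the stage.

\begin{lemma}\label{outcome}
Suppose a stage ends at step $t$ with an action of $Q_i$, of level $k$, and final state $s$. Then:
\begin{enumerate}
\item $s\in\St_{k-1}(\rho_t)$.
\item All roots in bundles of level $<k$, and all roots in bundles of level $k$ and index $<i$, are clear.
\item The flag of bundle $i$ is marked. For $t_0<t'\leq t$, its note for $(t',\tau)$ is marked iff $\tau$ is true under $O$.
\item In Case 1, both $f_0(x)$ and $f_1(x)$ are true under $O$. In Case 2, $z\in L_k$ iff $f(z)$ is false under $O$.
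\end{enumerate}
\end{lemma}

\begin{proof}
Marking turns a $(k-1)$-valuation of $\rho_t$ into another one, which gives clause 1. Clause 2 follows from $(k-1)$-regularity, from the definition of $\Omega_i^t$, and from the fact that only bundle $i$ is changed. For clause 3, the leaves of notes for steps $\geq t'$ are longer than $S_{t'}$. So once the notes for the earlier steps are set, the truth value of $\tau$ does not change again. For clause 4, marking preserves the values on $N$, and the certificates of Lemma \ref{cert} are valid for all $(k-1)$-valuations of $\rho_t$. Everything added to $O$ in later stages is longer than $S_t$.
\end{proof}

\section{The correctness of the construction}\label{correct}

\begin{theorem}\label{main}
There is a decidable oracle $O$ relative to which, for every $k\geq 1$,
\[\Sigma^p_k\neq\Sigma^p_{k+1}\qquad\mbox{and}\qquad\Delta^p_k=\Sigma^p_k\cap\Pi^p_k.\]
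Furthermore, relative to $O$, for any two disjoint sets $A_0,A_1\in\Sigma^p_k$ there is a set $C\in\Delta^p_k$ with $A_1\subseteq C$ and $A_0\cap C=\emptyset$.
\end{theorem}

\begin{proof}
Let $O$ be the oracle of Section \ref{oracle}. Each stage is a finite computation, since the conditions and strategies it needs can be found by exhaustive search. The membership of a string of length $\leq S_t$ is settled when the stage containing step $t$ ends. So $O$ is decidable.

{\em The hierarchy is infinite.} Every stage ends with an action of a pending requirement of index $\leq g$. So $g$ keeps a given value for only finitely many stages, and every hardness requirement eventually acts. By clause 4 of Lemma \ref{outcome} and (T3), $L_k\notin\Sigma^p_{k-1}$ for every $k\geq 2$. On the other hand, $L_k\in\Sigma^p_k$.

{\em Disjoint sets are separated.} Let $A_0,A_1\in\Sigma^p_k$ be disjoint, and let $Q_i=(k,f_0,f_1)$ define them as in (T3). By clause 4 of Lemma \ref{outcome}, $Q_i$ never acts. We claim that, for all but finitely many $x$, a correct plan for $(i,x)$ is written at the step $t$ to which $x$ belongs.

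At idle steps $t\geq i$ this follows from disjointness. As for active steps, each requirement acts at most once. So all but finitely many stages end with an action of some $Q_{i'}$ with $i'>i$. Consider an active step $t$ of such a stage. Let $t'\geq t$ be the last step of the stage, $k'$ the level of $Q_{i'}$, and $s$ the final state. We have $i<g$. Also, $Q_i$ is not refutable at step $t$, for otherwise a requirement of index $\leq i$ would have acted there. So the plan for $(i,x)$ is written in Part 2.

{\em Case 1:} $k'<k$. By clauses 2 and 3 of Lemma \ref{outcome}, the first marked flag found in (P1) is that of bundle $i'$. Its note for $(t,f_0(x))$ is marked iff $f_0(x)$ is true. So the plan outputs $0$ if $f_0(x)$ is false. Otherwise it outputs $1$, and $f_1(x)$ is false by disjointness.

{\em Case 2:} $k'\geq k$. By clause 2 of Lemma \ref{outcome}, all flags of level $<k$ are clear, so the plan proceeds to (P2). By clause 1,
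\[s\in\St_{k'-1}(\rho_{t'})\subseteq\St_{k-1}(\rho_t).\]
All roots in bundles of level $k$ and index $\leq i$ are clear. This again follows from clause 2, because either $k<k'$, or $k=k'$ and $i<i'$. Hence the $(k-1)$-valuation $\omega_s$ of $\rho_t$ belongs to $\Omega_i^t$. The probes in (P2) return its coordinates, and the plan is correct by Lemma \ref{sep}. This proves the claim.

Now consider the machine that, given $x$, computes $t$ and follows the plan for $(i,x)$. It reads each label from $O$, and evaluates each test by a query. It accepts iff the plan outputs $0$. The depth and the label lengths are at most $S_t^c$, and $S_t$ is polynomial in $|x|$. So we can clock the machine to run in polynomial time, and correct its finitely many exceptional inputs by a table. By (T3), it decides a set $C\in\Delta^p_k$. Correctness of the plans means that $A_1\subseteq C$ and $A_0\cap C=\emptyset$.

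{\em Post's theorem holds.} If $A\in\Sigma^p_k\cap\Pi^p_k$, take $A_1=A$ and let $A_0$ be its complement. Then $C=A$, so $A\in\Delta^p_k$. The inclusion $\Delta^p_k\subseteq\Sigma^p_k\cap\Pi^p_k$ holds relative to every oracle.
\end{proof}

\section{Some consequences}\label{conseq}

The separation clause of Theorem \ref{main} also removes the power of unambiguous nondeterminism at every level.

\begin{corollary}
Relative to $O$, the polynomial hierarchy is infinite, ${\rm UP}^{\Sigma^p_{k-1}}=\Delta^p_k$ for every $k\geq 1$, and ${\rm P}^{\rm NP}={\rm S}^p_2={\rm ZPP}^{\rm NP}$.
\end{corollary}

\begin{proof}
Take an unambiguous polynomial-time machine with a $\Sigma^p_{k-1}$ oracle. Let $A_b$ consist of the pairs $(x,m)$ such that the machine has an accepting path on $x$ whose $m$th nondeterministic choice is $b$. These are disjoint $\Sigma^p_k$ sets. A separator yields, bit by bit, a candidate path that is the accepting path whenever one exists. The candidate can be checked in $\Delta^p_k$. For the last assertion, both ${\rm S}^p_2$ and ${\rm ZPP}^{\rm NP}$ lie between ${\rm P}^{\rm NP}$ and $\Sigma^p_2\cap\Pi^p_2$ relative to every oracle.
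\end{proof}

The resemblance to the arithmetical hierarchy cannot extend to every structural property. The arithmetical classes $\Sigma_k$ have the reduction property, whereas the same property for $\Sigma^p_k$ would make the polynomial hierarchy finite \cite{GRS11}. There is also a difference in separation. In the arithmetical hierarchy it is disjoint $\Pi_k$ sets that can always be separated, while our oracle separates disjoint $\Sigma^p_k$ sets. Either property implies the equation in (\ref{shape}). We have not determined whether an infinite hierarchy can have separation for $\Pi^p_k$ at all levels.

\section{The proof of the switching lemma}\label{appendix}

This section is a technical appendix. It proves Lemma \ref{switch}, and a reader who knows Razborov's argument needs to note only two things: the value $\nil$ is never required to satisfy a conjunction, and the weight of each variable pays for its own alphabet.

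Order the conjunctions of $F$, and the literals within each. A conjunction is {\bf excluded} by a partial assignment if no total extension of that assignment satisfies it. Given $\sigma$, consider the following procedure. Find the first conjunction not excluded by the current assignment. If there is none, output ``false''. If all its variables are assigned, output ``true''. Otherwise read all its unassigned variables, add their values to the current assignment, and repeat. This procedure computes $F$ on the extensions of $\sigma$. Call $\sigma$ {\bf bad} if some run reads at least $r$ variables. It suffices to bound the probability that $\sigma$ is bad.

For each bad $\sigma$, fix such a run. Let $C_1,\ldots,C_m$ be the conjunctions whose variables it reads, let $B_1,\ldots,B_m$ be the corresponding nonempty sets of variables read, and let $\pi_1,\ldots,\pi_m$ be the values obtained. The sets $B_l$ are disjoint. Their union $B$ has $q\geq r$ elements.

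For each $l$, there is an assignment $\gamma_l$ of {\em ordinary} values to $B_l$ such that $\sigma\pi_1\ldots\pi_{l-1}\gamma_l$ satisfies $C_l$. Indeed, $C_l$ is not excluded by $\sigma\pi_1\ldots\pi_{l-1}$. If it requires a variable $v\in B_l$ to equal $c$, use $c$. Otherwise it forbids at most $w$ values of $v$, and $|A_v|>w$. Put $\sigma^*=\sigma\gamma_1\ldots\gamma_m$. Then
\begin{equation}\label{weight}
\Pr[\sigma]=\Pr[\sigma^*]\cdot\prod_{v\in B}\lambda_v,\qquad\mbox{where}\quad\lambda_v=\frac{p_v|A_v|}{1-p_v}.
\end{equation}

Associate with $\sigma$ a list of $q$ records, one for each variable of $B$, taken in the order $B_1,\ldots,B_m$. The record for $v\in B_l$ contains the position of the first literal on $v$ in $C_l$, a bit telling whether this is the last record for $B_l$, and the value $\pi_l(v)$.

From $\sigma^*$ and this list we can recover $\sigma$. Suppose we have obtained the assignment
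\[\sigma\pi_1\ldots\pi_{l-1}\gamma_l\ldots\gamma_m,\]
which for $l=1$ is $\sigma^*$. It satisfies $C_l$. It excludes all earlier conjunctions, because $\sigma\pi_1\ldots\pi_{l-1}$ does. So we can identify $C_l$. The next records then give $B_l$ and $\pi_l$, and we replace $\gamma_l$ by $\pi_l$. At the end we know $B$, and erasing it from $\sigma^*$ gives $\sigma$.

Now fix $\sigma^*$, and give each record the weight $\lambda_v$, where $v$ is the variable to which the decoding attaches it. Given the preceding records, there are at most $2w$ choices for the position and the bit of the next record. These determine $v$, and there are then at most $|A_v|+1$ choices for the value. So the total weight of the possible next records is at most
\[2w\cdot\max_v\,(|A_v|+1)\lambda_v\ \leq\ 8w\cdot\max_v\,p_v|A_v|^2\ \leq\ \frac14.\]
Hence the products of weights, summed over all decodable lists of length $q$, total at most $4^{-q}$. Since $\sigma$ is determined by $\sigma^*$ and its list, (\ref{weight}) gives
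\[\Pr[\sigma\mbox{ is bad}]\ \leq\ \sum_{\sigma^*}\Pr[\sigma^*]\sum_{q\geq r}4^{-q}\ \leq\ \frac43\cdot4^{-r}\ \leq\ 2^{-r}.\qquad\Box\]

\end{document}
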